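\documentclass{article}
\usepackage{amsmath,amssymb}

\def\P{\mathbf{P}}
\def\A{\mathbf{A}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cX{\mathcal{X}}
\def\dra{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\begin{center}
{\large\bf Simply connected families with arbitrarily large jumps\\
of the degree of irrationality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{6ex}

\section{Introduction}

Let $B\subset\P^r$ be a smooth complex curve, $D$ a line bundle of degree $d$
on $B$, and $a_I$ general sections of $D$. The hypersurface of $B\times\P^r$
with equation
$$\sum_{|I|=n}a_I(b)\,y^I=0$$
is a cover of $\P^r$ of degree $d$. By rescaling each fibre $\{b\}\times\P^r$
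around its point $(b,b)$, one degenerates $B\times\P^r$ to a non-trivial
projective bundle over $B$. In a suitable range of degrees, the hypersurface
can be made to follow this degeneration while remaining smooth.

We use these families, and their analogues over a surface, to measure how much
the degree of irrationality can grow under specialization.

The {\it degree of irrationality} $\irr(X)$ of a complex variety $X$ of
dimension $q$ is the least degree of a dominant rational map $X\dra\P^q$. Put
$$u(X)=\min\{\irr(X')\ :\ \hbox{there is a dominant rational map }X'\dra X\},$$
where $X'$ may have any dimension. Three well-known variants of $\irr$ lie
between $u(X)$ and $\irr(X)$: the stable degree of irrationality
$\mathrm{stab.irr}(X)=\min_k\irr(X\times\P^k)$; the invariant
$\mathrm{uni.irr}(X)$ of [BDELU], for which one requires $\dim X'=q$; and the
correspondence degree $\mathrm{corr.deg}(X,\P^q)$ of [Laz-Martin].

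By a {\it family} we mean a smooth projective morphism $\cX\to T$ with
connected fibres $X_t$, where $T$ is a smooth connected curve with a marked
point $0$. Problem 4.7 of [BDELU] asks how the various measures of
irrationality behave in families (see also [Chen-Martin], and the introduction
of [Lee]). We treat the following form of this problem:

\medskip\noindent
{\it Is any of these invariants lower semicontinuous, at least up to a constant
factor, or at least for simply connected varieties?}

\medskip
The published results closest to this question are the following.

\begin{itemize}
\item The gonality of curves cannot increase under specialization. The same
holds for the covering gonality in any dimension ([Gou-Kou]).

\item Kontsevich and Tschinkel ([Kon-Tsch]) proved that if the very general
fibre of a family is rational, then so is $X_0$.

\item Chen and Stapleton ([Chen-Stapleton]) proved that if the very general
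fibre has $\irr\leq d$, then $X_0$ has a dominant rational map of degree
$\leq d$ to a {\it ruled} variety. They deduced that $\irr(X_0)\leq d$ for
regular surfaces, hence for simply connected ones, and for strict Calabi--Yau
threefolds.

\item The classification of Huang, Jiang and Yang ([HJY]) gives the same
conclusion for abelian surfaces.

\item In the other direction, Bejleri, Chen, Church and DeVleming ([BCCD])
found families of surfaces in which $\irr$ drops on a dense subset of the base.
\end{itemize}

The positive results of Chen and Stapleton are obtained by showing that the
ruled variety is rational. In the families above it is far from rational, and
this leads to the following statement.

\medskip\noindent
{\sc Theorem.} {\it
\begin{itemize}
\item Let $q\geq3$ and $1\leq C<q-1$. For infinitely many integers $d$, there
is a family of simply connected varieties of dimension $q$, with ample
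canonical bundle, such that
$$u(X_t)=\irr(X_t)=d\quad\hbox{for all }t\neq0,
\qquad \irr(X_0)\geq u(X_0)>Cd.$$

\item If the fibres are not required to be simply connected, the same holds
for $q\geq2$ and $1\leq C<q$.

\item In any family of surfaces whose very general fibre has $\irr\leq d$, one
has $\irr(X_0)\leq d^2$.
\end{itemize}}

\noindent
{\sc Corollary.} {\it
\begin{itemize}
\item None of $\irr$, $\mathrm{stab.irr}$, $\mathrm{uni.irr}$ and
$\mathrm{corr.deg}$ is lower semicontinuous up to an absolute constant factor,
even among simply connected canonically polarized varieties.

\item The degree of irrationality is lower semicontinuous in all families of
simply connected varieties of dimension $q$ if and only if $q\leq2$. In each
dimension $q\geq3$, the difference $\irr(X_0)-\irr(X_t)$ is unbounded on such
families.
\end{itemize}}

Section 2 describes the degeneration and treats the case where the base is a
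curve. The point is that the trivial bundle of rank $r+1$ on a curve of degree
$p$ degenerates to a bundle whose smallest slope is only $-p/r$. One can
therefore take $d$ close to $np/r$, while the limit has degree of
irrationality close to $n\gon(B)$.

In Section 3 the curve is replaced by a simply connected surface fibred in
such curves. The last section proves the upper bound for surfaces.

\section{The case where the base is a curve}

\noindent{\sc Notation.}
\begin{itemize}
\item We fix $r\geq2$ and put $V=H^0(\P^r,\cO(1))$. On a variety $S$ with a
morphism to $\P^r$, we write $H$ for the pull-back of $\cO(1)$ and $U$ for the
kernel of the evaluation map $\mathrm{ev}:V\otimes\cO_S\to H$. It is a vector
bundle of rank $r$ with determinant $H^{-1}$. Line bundles are often written
additively, and their pull-backs are denoted by the same letter.

\item For a vector bundle $E$, we put $\P(E)=\Proj\Sym E$, and $\xi$ is its
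tautological line bundle. The direct image of $j\xi$ is $\Sym^jE$ for $j\geq0$.

\item A finite non-empty subset $Z$ of a variety is {\it Cayley--Bacharach}
for a line bundle $M$ if every section of $M$ vanishing at all points of $Z$
but one also vanishes at the last.
\end{itemize}

\subsection{Gonality and semistability}

For a vector bundle $G$ on a smooth projective curve of genus $g$, let
$\mu_{\min}(G)$ be the least slope of a non-zero quotient bundle. By Serre
duality, $H^1(G)=0$ if $\mu_{\min}(G)>2g-2$, and $G$ is globally generated if
$\mu_{\min}(G)>2g-1$. We also use two standard facts in characteristic zero
([Lazarsfeld2], \S6.4). Symmetric powers of a semistable bundle are
semistable. For $n>0$, the class $n\xi+D$ is ample on $\P(G)$ if
$n\mu_{\min}(G)+\deg D>0$.

\medskip\noindent
{\sc Proposition 2.1.} {\it
$1)$ Let $B$ be a smooth projective curve with a morphism to $\P^r$ whose
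image spans $\P^r$, and let $p=\deg H$. If $\gon(B)\geq p(1-1/r)$, then $U$ is
semistable, of slope $-p/r$.

$2)$ Let $\Sigma\subset\P^r$ be a smooth surface with $\Pic\Sigma=\Z H$, and
let $h=H^2$. If $B\in|NH|$ is integral, and is smooth except for at most one
node, then its normalization has gonality at least $(N-1)h-1$.}

\medskip
For 1), note that $U^\vee$ is globally generated and that $H^0(U)=0$. A
quotient bundle $Q$ of $U^\vee$, of rank between $1$ and $r-1$, is thus
globally generated and not trivial. Its determinant is then globally generated
of positive degree, so $\deg Q\geq\gon(B)$. The slope of $Q$ is at least
$\gon(B)/(r-1)\geq p/r$, which is the slope of $U^\vee$.

For 2), we follow Lazarsfeld's argument for smooth complete intersection
curves ([Lazarsfeld1]). Let $\nu:\widetilde B\to B$ be the normalization, and
$A$ a line bundle of degree $k>0$ on $\widetilde B$ generated by two sections.
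Let $A'\subset\nu_*A$ be the $\cO_B$-module that they generate, and let $G$ be
the kernel of $\cO_\Sigma^2\to A'$. As $A'$ is pure of dimension one, $G$ is
locally free of rank $2$. It satisfies
$$H^0(G)=0,\qquad c_1(G)=-NH,\qquad c_2(G)=\chi(A')-\chi(\cO_B)\leq k+1.$$
Suppose that $c_2(G)<(N-1)h$. Then $4c_2(G)<N^2h=c_1(G)^2$. By Bogomolov's
inequality ([Huy-Lehn], \S3.4), $G$ is not slope semistable. So there is an
exact sequence
$$0\to\cO(-aH)\to G\to I\otimes\cO(-(N-a)H)\to0$$
with $a<N/2$, where $I$ is the ideal of a finite subscheme. Since $H^0(G)=0$,
we have $a\geq1$. Hence $c_2(G)\geq a(N-a)h\geq(N-1)h$, a contradiction. Thus
$k+1\geq(N-1)h$.

\medskip
From now on, $\Sigma$ is $\P^2$ if $r=2$, and a very general complete
intersection of $r-2$ quartics if $r\geq3$. It is simply connected and spans
$\P^r$, and $\Pic\Sigma=\Z H$ by the Noether--Lefschetz theorem. For
$N\geq2r$, the integers
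$$p=Nh,\qquad\gamma=(N-1)h-1\eqno(1)$$
satisfy $\gamma\geq p(1-1/r)$, and $\gamma/p$ tends to $1$ as $N$ grows. An
integral member of $|NH|$ spans $\P^r$. So $U$ is semistable on the
normalization of every curve as in 2).

\subsection{Formulas for the degeneration}

Let $S$ be a smooth projective variety with a morphism to $\P^r$, and let $t$
be the coordinate on $\A^1$. On $S\times\A^1$, let $\cE$ be the kernel of the
surjection
$$(V\otimes\cO)\oplus H\longrightarrow H,\qquad(v,w)\mapsto\mathrm{ev}(v)-tw.$$
This is the usual degeneration of an extension to the split extension. The
bundle $\cE$ has rank $r+1$ and trivial determinant. It restricts to
$V\otimes\cO_S$ for $t\neq0$, and to $U\oplus H$ for $t=0$. The fibres of
$\P(\cE)\to\A^1$ are therefore
$$W_t=S\times\P^r\quad(t\neq0),\qquad W_0=\P(U\oplus H).$$
The summand $H$ defines a section $z$ of $\xi-H$ on $W_0$, which is a non-zero
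linear form on each fibre over $S$.

Let $D$ be a line bundle on $S$, and $n\geq2r$. Put
$$L=n\xi+D,\qquad m=n-r-1,\qquad M=m\xi+K_S+D.$$

\noindent
{\sc Proposition 2.2.} {\it Suppose that $L$ is ample and globally generated
on $W_0$, and that $H^1(W_0,L)=0$.

$1)$ Over a Zariski neighbourhood $T$ of $0$ in $\A^1$, there is a family
whose fibre $X_t$ is a divisor of class $L$ in $W_t$.

$2)$ The canonical bundle of $X_t$ is the restriction of $M$. If $M$ is ample
on $W_0$, one can choose $T$ so that all the $K_{X_t}$ are ample.}

\medskip
Indeed, a general section of $L$ on $W_0$ defines a divisor $X_0$ which is
smooth by Bertini's theorem, and connected because it is ample. Since
$H^1(W_0,L)=0$, this section extends to $\P(\cE)$ over a neighbourhood of $0$.
Its zero scheme is smooth over the base along $X_0$. By properness, it is
smooth with connected fibres over a smaller neighbourhood. Finally
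$K_{W_t}=-(r+1)\xi+K_S$, because $\det\cE$ is trivial. So 2) follows from
adjunction and the openness of ampleness.

\subsection{Lower bounds}

The first part of the next proposition is the trace argument used in
[Lopez-Pirola], [Bastianelli] and [BDELU]. We include the proof because here
$X'$ may have larger dimension than $X$.

\medskip\noindent
{\sc Proposition 2.3.1.} {\it Let $X$ be smooth and projective of dimension
$q\geq1$, let $X'\dra X$ be dominant, and let $\varphi:X'\dra\P^{\dim X'}$ be
dominant of degree $\delta$. For $y$ general, let $Z$ be the image of
$\varphi^{-1}(y)$ in $X$, so that $|Z|\leq\delta$.

$1)$ The set $Z$ is Cayley--Bacharach for $K_X$.

$2)$ It avoids any proper closed subset of $X$ fixed in advance.

$3)$ If $\pi:X\to S$ is a morphism fixed in advance, all fibres of
$Z\to\pi(Z)$ have the same cardinality.}

\medskip
Compose the local inverses of $\varphi$ near $y$ with the map to $X$. This
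gives $\delta$ holomorphic submersions $\sigma_1,\ldots,\sigma_\delta$ from a
neighbourhood of $y$ to $X$, and 2) is clear. As $y$ is general,
$\sigma_i(y)=\sigma_j(y)$ only if $\sigma_i=\sigma_j$, and likewise for the
maps $\pi\sigma_i$. The equivalence relations $\sigma_i=\sigma_j$ and
$\pi\sigma_i=\pi\sigma_j$ on the indices are preserved by the monodromy of
$\varphi$, which is transitive. Each of them therefore has classes of constant
size, which gives 3).

For $\omega\in H^0(K_X)$, the sum $\sum\sigma_i^*\omega$ is the trace of a
holomorphic $q$-form on a smooth projective model of $X'$. It extends to a
holomorphic $q$-form on projective space, so it is zero. If $\omega$ vanishes
at all points of $Z$ except possibly $\sigma_1(y)$, the value of this sum at
$y$ is a positive integer multiple of $(\sigma_1^*\omega)(y)$. Since
$\sigma_1$ is a submersion, $\omega$ vanishes at $\sigma_1(y)$. This proves 1).

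\medskip
Note also that, by Riemann--Roch, a Cayley--Bacharach set for the canonical
bundle of a smooth curve $B$ has at least $\gon(B)$ elements.

\medskip\noindent
{\sc Proposition 2.3.2.} {\it Let $S=B$ be a smooth curve on which $U$ is
semistable. Put $p=\deg H>0$ and $d=\deg D$, and suppose that $d\geq np/r$.
Let $Z\subset W_t$ be Cayley--Bacharach for $M$, and suppose that it consists
of $a$ points above each of $c$ points of $B$, with $a\leq m+1$.

$1)$ If $t\neq0$, then $|Z|\geq d$.

$2)$ If $t=0$ and $z$ vanishes at no point of $Z$, then $|Z|\geq(m+2)p$.}

\medskip
Let $\Delta$ be the reduced divisor on $B$ formed by the $c$ points. In a
projective space, $a$ distinct points impose independent conditions on forms
of any degree $\geq a-1$.

Suppose $t\neq0$ and $c<d$. Then $H^1(K_B+D-\Delta)=0$, so sections of $M$ can
be prescribed independently on the fibres above $\Delta$. Some section is then
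non-zero at exactly one point of $Z$, which is excluded. This proves 1).

Now let $t=0$, and put $j=a-1$, so that $0\leq j\leq m$. Multiplication by
$z^{m-j}$ turns sections of
$$G=K_B\otimes D\otimes H^{m-j}\otimes\Sym^j(U\oplus H)$$
into sections of $M$. The bundle $\Sym^j(U\oplus H)$ is the sum of the
semistable bundles $\Sym^iU\otimes H^{j-i}$, the least of whose slopes is
$-jp/r$. If $g$ is the genus of $B$, it follows that
$$\mu_{\min}(G)=2g-2+c_j,\qquad\hbox{where}\quad c_j=d+(m-j)p-jp/r.$$
If $c<c_j$, then $H^1(G(-\Delta))=0$, and the values of a section of $G$ at the
points of $\Delta$ can be prescribed. Take the value $0$ at all of them but
one. At the remaining point take a form of degree $j$ which is non-zero at
exactly one of the $j+1$ points of $Z$ in that fibre. As $z$ does not vanish
on $Z$, we obtain a section of $M$ which is non-zero at exactly one point of
$Z$. This is excluded, so $c\geq c_j$ and
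$$|Z|\geq(j+1)c_j.$$
The right-hand side is a concave function of $j$, so it is enough to bound it
for $j=0$ and $j=m$. Since $n\geq2r$, we have $d\geq2p$ and $m+1\geq r$. Hence
$$c_0=d+mp\geq(m+2)p,\qquad
(m+1)c_m\geq(m+1)\,\frac{r+1}{r}\,p\geq(m+2)p,$$
and 2) follows.

\medskip\noindent
{\sc Proposition 2.3.3.} {\it Let $B\subset\P^r$ be a smooth curve of degree
$p$ and genus $g\geq1$ spanning $\P^r$, with
$\gon(B)\geq\gamma\geq p(1-1/r)$. Let $n\geq2r$, and let $d$ be an integer
such that
$$np/r+2g-1<d\leq(n-r+1)\gamma.$$
Then there is a family of canonically polarized varieties of dimension $r$ with
$$u(X_t)=\irr(X_t)=d\quad(t\neq0),\qquad u(X_0)\geq(n-r+1)\gamma.$$}

Take $S=B$ and $D$ of degree $d$. By Proposition 2.1, $U$ is semistable. So
$$\mu_{\min}\bigl(\Sym^n(U\oplus H)\otimes D\bigr)=d-np/r>2g-1.$$
On $W_0$, the bundle $L$ is therefore ample and globally generated, with
$H^1=0$. The bundle $M$ is ample as well, since $m\geq1$ and
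$2g-2+d-mp/r>0$. Proposition 2.2 provides the family. For $t\neq0$, the
projection $X_t\to\P^r$ has degree $d$, so $\irr(X_t)\leq d$.

Let $t$ be arbitrary, let $X'$ dominate $X_t$, and let $Z\subset X_t$ be given
by Proposition 2.3.1 for a map of degree $\irr(X')$. It consists of $a$ points
above each of $c$ points of $B$, and it is Cayley--Bacharach for $M$. If
$t=0$, it avoids the zeros of $z$. Proposition 2.3.1 also applies to the
dominant map $X'\dra B$, and gives $c\geq\gon(B)\geq\gamma$.

If $a\geq m+2$, then $|Z|\geq(m+2)\gamma=(n-r+1)\gamma\geq d$. If $a\leq m+1$,
Proposition 2.3.2 gives $|Z|\geq d$ for $t\neq0$, and
$|Z|\geq(m+2)p\geq(m+2)\gamma$ for $t=0$. Since $\irr(X')\geq|Z|$, the
proposition is proved.

\medskip
To deduce the second part of the theorem, put $r=q$. Choose $N\geq 2r$ so that
the integers (1) satisfy $r\gamma/p>C$, and let $B\in|NH|$ be smooth. Take
$d=\lfloor np/r\rfloor+2g$. The quotient $(n-r+1)\gamma/d$ tends to
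$r\gamma/p$ as $n$ grows, so it exceeds $C$ for all large $n$.

\subsection{Examples}

Let $B$ be a smooth plane cubic, so that $r=2$, $p=3$, $g=1$ and $\gamma=2$.
For odd $n\geq9$ one can take $d=(3n+3)/2$, and then $u(X_0)\geq2n-2$. For
$n=9$, this gives surfaces in $B\times\P^2$ with degree of irrationality $15$,
which have a smooth limit with degree of irrationality at least $16$.

\medskip\noindent
{\sc Remark 2.4.} The generic fibre of $X_0\to B$ is a hypersurface of degree
$n$ in $\P^r$ over $\C(B)$. Linear projection gives a map of degree $n$ from
$X_0$ to the ruled variety $B\times\P^{r-1}$. In Proposition 2.3.3, applied
with $\gamma=\gon(B)$, one thus has
$$(n-r+1)\gon(B)\leq\irr(X_0)\leq n\gon(B).$$
In particular this construction cannot give a factor larger than $r$. The two
values $d$ and $n\gon(B)$ are the degrees of $L$ on a horizontal copy of $B$
and on a union of $\gon(B)$ vertical lines. This agrees with the principle of
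Levinson, Stapleton and Ullery ([LSU]) that the degree of irrationality of a
very positive divisor is governed by the fibrations in curves of the ambient
variety.

\section{The simply connected case}

Let $q\geq3$ and $1\leq C<q-1$, and put $r=q-1$. Choose $N\geq2r$ so that the
integers (1) satisfy $r\gamma/p>C$.

\subsection{The base surface}

Choose a Lefschetz pencil in $|NH|$ on $\Sigma$. Each member is smooth except
for at most one node. Each member is also integral, since two curves of classes
$aH$ and $(N-a)H$, with $0<a<N$, have intersection number at least $N-1>1$.

Pull the pencil back by a morphism $\P^1\to\P^1$ of degree $p$ which is
unramified above the singular members. The total space is a smooth divisor
$$S\subset\Sigma\times\P^1$$
of class $NH+pF$, where $F$ denotes the pull-back of $\cO_{\P^1}(1)$. This class
is ample, so $S$ is connected and simply connected by the Lefschetz hyperplane
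theorem. We write $B_s$ for the fibre of $S$ above $s\in\P^1$.

\medskip\noindent
{\sc Proposition 3.1.} {\it A Cayley--Bacharach set for $K_S$ which avoids the
singular fibres has at least $\gamma$ elements.}

\medskip
Suppose that $Y$ is such a set, with $|Y|<\gamma$. It lies in at most $p-1$
fibres. By adjunction, $K_S$ is the restriction of $K_\Sigma+NH+(p-2)F$. The
sections of $\cO_{\P^1}(p-2)$ separate any $p-1$ points. Moreover
$H^0(\Sigma,K_\Sigma+NH)$ surjects onto $H^0(K_{B_s})$, because
$H^1(K_\Sigma)=0$. So sections of $K_S$ can be prescribed independently on the
fibres that meet $Y$.

For such a fibre, $Y\cap B_s$ is then Cayley--Bacharach for $K_{B_s}$. By
Proposition 2.1 it has at least $\gon(B_s)\geq\gamma$ elements, a
contradiction.

\subsection{The family}

Apply the construction of 2.2 to the morphism $S\to\Sigma\subset\P^r$. Let
$\rho_t:W_t\to\P^1$ be the projection. Its fibre $W_{t,s}$ is the projective
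bundle obtained by applying the same construction to $B_s$.

Choose positive integers $n_0$ and $k_0$ such that
$$Cp/\gamma<n_0/k_0<r.$$
On the normalization of {\it every} fibre $B_s$, the bundle $U$ is semistable,
by 2.1. Since $k_0p-n_0p/r>0$, the class $n_0\xi+k_0H$ is ample on the
normalization of each $W_{0,s}$, and hence on $W_{0,s}$. It is thus relatively
ample over $\P^1$. So
$$A=n_0\xi+k_0H+l_0F$$
is ample on $W_0$ for some integer $l_0$.

Put $n=\nu n_0$, $k=\nu k_0$ and $d=kp$. For every large integer $\nu$, the
class $\nu A$ is very ample, the two classes $\nu A\pm K_{W_0}$ are ample,
$n\geq2r$, and
$$R:=(n-r+1)\gamma>Cd.$$
Fix such a $\nu$, and take $D=kH+lF$ with $l\geq\nu l_0$. On $W_0$, the bundle
$L$ is then very ample and $M=K_{W_0}+L$ is ample. Also $H^1(W_0,L)=0$, by
Kodaira's vanishing theorem.

We impose one more condition on $l$. The sheaf $(\rho_t)_*(m\xi+K_S+kH)$ is a
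vector bundle on $\P^1$ which does not depend on $l$, and its formation
commutes with base change outside a finite set. Its twist by $\cO(l)$ separates
any $R$ points once $l$ is large. Only two cases have to be considered, $t=0$
and $t\neq0$. So we can choose $l$ such that the restriction map
$$H^0(W_t,M)\longrightarrow\bigoplus_{s\in\Lambda}H^0(W_{t,s},M)\eqno(2)$$
is surjective for every $t$, and for every set $\Lambda$ of at most $R$ points
of $\P^1$ outside a fixed finite set. Neither $d$ nor $R$ depends on $l$.

\medskip\noindent
{\sc Proposition 3.2.} {\it With these choices, the fibres of the family of
Proposition $2.2$ are simply connected and canonically polarized, of dimension
$r+1$. They satisfy
$$u(X_t)=\irr(X_t)=d\quad(t\neq0),\qquad u(X_0)\geq R.$$}

The variety $W_0$ is a projective bundle over $S$, so it is simply connected.
By the Lefschetz theorem, so is its smooth ample divisor $X_0$. The other
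fibres are diffeomorphic to $X_0$. They are all canonically polarized by
Proposition 2.2.

For $t\neq0$, consider the projection of $X_t\subset S\times\P^r$ to the
rational variety $\P^1\times\P^r$. Its general fibre is a divisor of class
$kH$ on a curve $B_s$. It thus has degree $kp=d$, and $\irr(X_t)\leq d$.

Now let $t$ be arbitrary, let $X'$ dominate $X_t$, and let $Z\subset X_t$ be
given by Proposition 2.3.1 for a map of degree $\irr(X')$. We must show that
$|Z|\geq R$ if $t=0$, and that $|Z|\geq d$ otherwise. As $R>d$, we may assume
that $|Z|<R$. By Proposition 2.3.1, $Z$ avoids the singular fibres of $\rho_t$,
the finitely many fibres excluded in (2), and, if $t=0$, the zeros of $z$.

Let $Y$ be the image of $Z$ in $S$, and let $a$ be the number of points of $Z$
above each point of $Y$. Proposition 2.3.1, applied to $X'\dra S$, shows that
$Y$ is Cayley--Bacharach for $K_S$. So $|Y|\geq\gamma$ by Proposition 3.1. From
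$$a\gamma\leq|Z|<R=(m+2)\gamma$$
we get $a\leq m+1$.

The set $Z$ is Cayley--Bacharach for $M$, and it lies in fewer than $R$ fibres
of $\rho_t$. Let $W_{t,s}$ be one of them. By (2), the set $Z\cap W_{t,s}$ is
Cayley--Bacharach for the restriction of $M$ to $W_{t,s}$. This restriction is
$m\xi+K_{B_s}+kH$, and $kH$ has degree $d\geq np/r$ on $B_s$. Proposition 2.3.2
therefore applies to $Z\cap W_{t,s}$. For $t\neq0$ it gives $|Z|\geq d$. For
$t=0$ it gives $|Z|\geq(m+2)p\geq R$, contrary to our assumption.

This proves the proposition, and the first part of the theorem follows by
letting $\nu$ grow. The corollary follows from that part, together with the
case of curves and the theorem of Chen and Stapleton on regular surfaces.

\medskip\noindent
{\sc Example.} For $r=2$ and $N=5$ one has $p=5$ and $\gamma=3$, and one can
take $n_0=9$, $k_0=5$. For every large $\nu$, this gives simply connected
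threefolds with degree of irrationality $25\nu$, which have a smooth limit
whose stable degree of irrationality is at least $27\nu-3$.

\section{The case of surfaces}

Let $\cX\to T$ be a family of surfaces whose very general fibre has
$\irr\leq d$. The same bound then holds for the geometric generic fibre. After
a finite base change, there is a dominant rational map
$\varphi:\cX\dra\P^2\times T$ over $T$, of degree $\leq d$.

We start as in [Chen-Stapleton]. The valuation defined by $X_0$ restricts to a
divisorial valuation of the function field of $\P^2\times T$, and the extension
of residue fields has degree $\leq d$. The corresponding divisor is either
$\P^2\times\{0\}$ or is exceptional over a smooth variety. In the second case
it is ruled, by Abhyankar's lemma ([Koll\'ar], VI.1.2). In both cases we obtain
a smooth projective curve $B$ and a dominant map
$$X_0\dra B\times\P^1$$
of degree $\leq d$. Hence $\irr(X_0)\leq d\gon(B)$.

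It remains to show that $\gon(B)\leq d$. We may assume that $B$ has positive
genus, so that $X_0\to B$ is a morphism. On the generic fibre of $\cX$, take the
moving part of the inverse image of a general line of $\P^2$ over $\C(T)$. It is
an integral curve with positive self-intersection. Let $\Gamma$ be its closure
in $\cX$. The effective divisor $\Gamma\cap X_0$ has the same
self-intersection, so it is not contained in fibres of $X_0\to B$. One of its
components therefore dominates $B$. The same is then true of some component
$\Gamma_0$ of the fibre above $0$ of the normalization of $\Gamma$.

The surface $\Gamma$ has a dominant rational map of degree $\leq d$ to
$\P^1\times T$ over $T$. The valuation argument above, applied to $\Gamma_0$,
gives a map of degree $\leq d$ from $\Gamma_0$ to a rational curve. The
gonality of a curve is at most that of any curve dominating it. Hence
$\gon(B)\leq d$ and $\irr(X_0)\leq d^2$, which is the last part of the theorem.

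\medskip\noindent
{\sc Remark 4.1.} For surfaces, Section 2 gives quotients
$\irr(X_0)/\irr(X_t)$ arbitrarily close to $2$. We do not know whether $d^2$
can be replaced by $2d$. More generally, we do not know whether this quotient is
bounded in each fixed dimension.

\bigskip\noindent
{\sc References.}

\medskip\noindent
[Bastianelli] F. Bastianelli, On symmetric products of curves,
{\it Trans. Amer. Math. Soc.} 364 (2012).

\medskip\noindent
[BCCD] D. Bejleri, N. Chen, B. Church, K. DeVleming, Irrationality and
Noether--Lefschetz loci in the moduli space of K3 surfaces, arXiv:2611.14294.

\medskip\noindent
[BDELU] F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, B. Ullery, Measures
of irrationality for hypersurfaces of large degree, {\it Compositio Math.} 153
(2017), 2368--2393; arXiv:1511.01359.

\medskip\noindent
[Chen-Martin] N. Chen, O. Martin, A primer on measures of irrationality,
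arXiv:2509.03783.

\medskip\noindent
[Chen-Stapleton] N. Chen, D. Stapleton, Fano hypersurfaces with arbitrarily
large degrees of irrationality, {\it Forum Math. Sigma} 8 (2020), e24.

\medskip\noindent
[Gou-Kou] F. Gounelas, A. Kouvidakis, Measures of irrationality of the Fano
surface of a cubic threefold, {\it Trans. Amer. Math. Soc.} 371 (2019).

\medskip\noindent
[HJY] S. Huang, Z. Jiang, X. Yang, Degree of irrationality of abelian surfaces,
arXiv:2609.02169.

\medskip\noindent
[Huy-Lehn] D. Huybrechts, M. Lehn, {\it The geometry of moduli spaces of
sheaves}, second edition, Cambridge University Press, 2010.

\medskip\noindent
[Koll\'ar] J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer,
1996.

\medskip\noindent
[Kon-Tsch] M. Kontsevich, Y. Tschinkel, Specialization of birational types,
{\it Invent. Math.} 217 (2019).

\medskip\noindent
[Lazarsfeld1] R. Lazarsfeld, Lectures on linear series, in {\it Complex
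algebraic geometry}, IAS/Park City Math. Ser. 3, Amer. Math. Soc., 1997.

\medskip\noindent
[Lazarsfeld2] R. Lazarsfeld, {\it Positivity in algebraic geometry II},
Springer, 2004.

\medskip\noindent
[Laz-Martin] R. Lazarsfeld, O. Martin, Measures of association between
algebraic varieties, {\it Selecta Math.} 29 (2023).

\medskip\noindent
[Lee] Y. Lee, Degree of irrationality of a product of two elliptic curves,
arXiv:2608.22178.

\medskip\noindent
[Lopez-Pirola] A. F. Lopez, G. P. Pirola, On the curves through a general point
of a smooth surface in $\P^3$, {\it Math. Z.} 219 (1995).

\medskip\noindent
[LSU] J. Levinson, D. Stapleton, B. Ullery, Minimal degree fibrations in curves
and the asymptotic degree of irrationality of divisors, preprint, 2023.

\end{document}
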